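\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,xcolor,geometry,cite}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\step}[1]{\par\smallskip{\color{blue}Step #1:}}

\title{Periodic interface modes without transport:\\ flat bands in continuum waveguides}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A jump of the Chern number or of the $\Z_2$ index forces interface modes to propagate. In continuum models without such an index, periodicity along the interface has been expected to do the same, since periodic Schr\"odinger operators have no flat bands. We show that it does not. We construct a smooth, bounded, real potential on $\R^2$, periodic along a line and converging exponentially to a doubly periodic potential away from it, whose Schr\"odinger operator has an isolated eigenvalue of infinite multiplicity in a bulk gap. Thus periodicity in one direction does not imply absolutely continuous spectrum. The example also gives a dielectric photonic crystal waveguide whose group velocity vanishes at every quasi-momentum. More generally, with the bulk fixed, every sufficiently small even analytic dispersion relation is realized exactly. The exponential rate can be made as large as we wish by choosing the bulk, whereas for a given bulk a sufficiently large rate excludes flat bands.
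\end{abstract}

\section{Introduction and main results}
\subsection{Introduction}
The bulk-interface correspondence (BIC) of the quantum Hall effect makes two predictions: modes appear at an interface, and they carry something along it. When the bulks differ by a quantized index, both predictions are theorems. A jump of the Chern number or of the Fu-Kane-Mele $\Z_2$ index fills the bulk gap with absolutely continuous spectrum \cite{BW,BC}. Recent work covers curved interfaces \cite{DSZ} and mobility gaps \cite{BY}.

Much less is known without a quantized index. Qiu and Zhang \cite{QZ} proved a BIC for lattice systems with nonconserved spin, in which the interface Hamiltonian approaches the bulk ones exponentially. They interpret the in-gap modes as transport channels, and they propose to extend the theory to continuum models and to electronic and photonic media without internal degrees of freedom. Interface modes have been constructed in a number of such media \cite{FLW,LLQZ}, but no index obliges them to move. This leads to a basic question: \emph{in a scalar continuum model, must the modes of a perfectly periodic interface propagate?} Equivalently, can an interface band be flat?

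Flat bands are common on lattices, but the evidence in the continuum has pointed the other way. Thomas \cite{Thomas} proved that a fully periodic Schr\"odinger operator has none. The same holds for planar periodic waveguides with hard walls \cite{SW}, and for potentials that are periodic in some directions and decay superexponentially in the others \cite{FK}. The known continuum examples rely on a magnetic field (Landau levels), on a matrix structure \cite{TKV}, or on leading coefficients too rough for unique continuation \cite{Filonov}. For a waveguide inside a crystal, the problem of excluding bound states was raised by Kuchment and Ong \cite{KO}; see also the survey \cite{Kuchment}. The closest result is due to Hoang and Radosz \cite{HR}, who excluded eigenvalues for the planar Helmholtz equation when the crystal is modified only in a strip of finite width.

The following thought experiment suggests that an exponential tail can change the answer. Imagine a crystal containing two families of straight wires, at angles $\pm45^\circ$ to the interface, which cross without interacting. At an energy in the gap, a wave loses a factor $2$ from one crossing to the next. Now couple the two families, with strength $c_j$, at every crossing in the $j$-th row from the interface. A wave can leave the interface along one family and return along the other, and it lands $j$ periods from where it started. Informally,
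\begin{equation}\label{eq_idea}
\text{coupling $c_j$ in row $j$}\quad\Longrightarrow\quad\text{change of the band}\ \propto\ 4^{-j}c_j\cos jk .
\end{equation}
Each Fourier coefficient of the band then has its own control, and one may hope to cancel all of them.

In this paper, we turn \eqref{eq_idea} into an exact construction for $-\Delta+V$. Theorem \ref{thm_main} shows that the interface band can be prescribed freely near a constant, with the bulk held fixed. The constant band gives bound states, and hence a negative answer to the question above, for both electrons and light (Corollary \ref{cor_flat}). To our knowledge, this is the first Schr\"odinger operator with a bounded real scalar potential, periodic in one direction, that has an eigenvalue.

\subsection{Setting and main results}
As in \cite{QZ}, the interface is the line $\{x_1=0\}$.

\begin{definition}[periodic interface model]\label{def_model}
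The bulk Hamiltonian is $\HH_0=-\Delta+V_0$ on $L^2(\R^2)$, with $V_0$ real, bounded and $\Z^2$-periodic. An interface Hamiltonian with decay rate $\gamma>0$ is $\HH_e=\HH_0+W$, where $W$ is real and
\[
W(x_1,x_2+1)=W(x_1,x_2),\qquad |W(x)|\le Ce^{-\gamma|x_1|}.
\]
\end{definition}

For $k\in\R$, let $\HH_e(k)$ be the Floquet fiber acting on functions with $\psi(x_1,x_2+1)=e^{ik}\psi(x)$ that are square integrable on $\R\times(0,1)$. Its eigenvalues in a gap of $\HH_0$ are the interface bands. We first record that a rate which is large compared with the bulk potential rules out a flat band.

\begin{proposition}\label{prop_fast}
If $E\in\R\setminus\Spec(\HH_0)$ and $\gamma>2\pi+\frac8\pi\|V_0-E\|_\infty$, then $E$ is not an eigenvalue of $\HH_e$.
\end{proposition}

The proof, given in Section 4, follows the ideas of \cite{Thomas,HR}. Our main result shows that no single rate works for all bulks. Let $\mathcal F(r,\delta)$ be the set of even, $2\pi$-periodic functions that are real on $\R$, and analytic and bounded by $\delta$ on $\{|\im k|\le r\}$.

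\begin{theorem}\label{thm_main}
Let $\gamma>0$. There exist a smooth real $\Z^2$-periodic potential $V_0$, even in $x_1$, an energy $E\ge 2+\max V_0$, an open interval $\mathcal I\ni E$ disjoint from $\Spec(\HH_0)$, and numbers $r,\delta>0$, with the following property.

For every $f\in\mathcal F(r,\delta)$ there is a smooth real $W$, $1$-periodic in $x_2$ and even in $x_1$, such that $|W(x)|\le e^{-\gamma|x_1|}$ and
\begin{equation}\label{eq_main}
\Spec(\HH_e(k))\cap\mathcal I=\{E+f(k)\}\qquad\text{for all }k\in\R .
\end{equation}
This eigenvalue is simple, and its eigenfunction is odd in $x_1$.
\end{theorem}

\begin{corollary}[interface modes without transport]\label{cor_flat}
Take $f=0$ in Theorem \ref{thm_main}, and let $P$ be the spectral projection of $\HH_e$ for $\mathcal I$.
\begin{itemize}
\item[i)] $E$ is an isolated eigenvalue of $\HH_e$ of infinite multiplicity. Eigenfunctions that decay exponentially in all directions are dense in the eigenspace.
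\item[ii)] $e^{-i\tau\HH_e}P=e^{-i\tau E}P$ for all times $\tau$, and $P[\HH_e,\Lambda]P=0$ for every smooth switch function $\Lambda(x_2)$. Hence no state in the range of $P$ carries a current along the interface.
\item[iii)] Statement i) also holds for $-\Delta+V_0+W$ on $\{x_1>0\}$ with the Dirichlet boundary condition.
\item[iv)] Put $\varepsilon_0=E-V_0$ and $\varepsilon=\varepsilon_0-W$. These are smooth permittivities, both at least $1$. The point $1$ lies in a spectral gap of the photonic crystal $-\varepsilon_0^{-1}\Delta$, and it is an isolated eigenvalue of infinite multiplicity of the waveguide $-\varepsilon^{-1}\Delta$.
\end{itemize}
\end{corollary}

Both statements are proved in Section 5. We sketch the argument here. The bulk is separable in the diagonal coordinates, so that the two families of wires decouple exactly. Neighboring parallel wires are still weakly coupled, and this error accumulates over $j$ rows, so \eqref{eq_idea} is not accurate uniformly in $j$. We absorb the error by expanding in powers of an exact Floquet multiplier $m\approx e^{ik/2}$ of the bulk, on a level curve of $|m|$ at complex $k$. In the Wiener algebra of that curve, a contraction argument chooses the $c_j$ so as to remove all nonnegative powers of $m$ from the dispersion equation. The equation is real for real $k$, and the maximum principle then removes the negative powers as well.

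Two ingredients have older sources. Separable models of crystals with thin dielectric walls were used by Figotin and Kuchment \cite{FiK}. Matching a summable sequence of couplings with an element of a weighted Wiener algebra is familiar from Baxter's theorem \cite{Baxter} and from one-dimensional inverse scattering.

\subsection{Further discussions}
Thomas's method continues a flat band analytically to large $\im k$. In our bulk the essential spectrum of the fiber meets $E$ along a curve that separates the real axis from $i\infty$. Continuation past this curve uses up the decay of $W$. This is why Theorem \ref{thm_main} is compatible with Proposition \ref{prop_fast}, and why $V_0$ must depend on $\gamma$.

Adding a potential well in further variables gives, in every dimension $d\ge2$, a smooth bounded potential that is periodic in one direction and has an eigenvalue.

Our result does not contradict the identity of \cite{QZ}, whose terms would all vanish here. It shows that in a continuum theory without a quantized index, propagation needs a separate proof even after interface modes have been found. Our examples have the same crystal on both sides, or a crystal facing a hard wall. We do not settle whether a flat band can occur between two different crystals joined by a layer of finite width.

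\subsection{Notations}
\begin{itemize}
\item[i)] $P_\phi$ is the orthogonal projection onto a unit vector $\phi$. Inner products are linear in the second argument.
\item[ii)] Given $\gamma$, we fix $\beta\ge2$ with $\beta^4\ge e^\gamma$. We put $R=1000\beta^2$ and $\mathbb A=\{\xi\in\mathbb C:1/R\le|\xi|\le R\}$.
\item[iii)] $N$ is a large integer, $\ell=2N+\frac32$ and $Q=(-\ell/2,\ell/2)$. Bounded operators on $L^2(Q)$ and $L^2(Q^2)$ are extended by zero to $L^2(\R)$ and $L^2(\R^2)$.
\item[iv)] In Sections 2.2, 3 and 5, the symbols $o(\cdot)$ and $O(\cdot)$ refer to $N\to\infty$ with $\beta$ fixed. They are uniform in all other variables, including $f$.
\end{itemize}

\section{Preliminaries}
\subsection{A one-dimensional crystal with a cavity}
For an even function $0\le\vartheta\in C_c^\infty((-\frac14,\frac14))$, define
\[
v(s)=-\sum_{n\ge0}\big[\vartheta(s-\tfrac54-n)+\vartheta(s+\tfrac54+n)\big],\qquad h=-\frac{d^2}{ds^2}+v,\qquad \Sigma=\Spec(h).
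\]
Let $M(\lambda)$ be the transfer matrix across a unit interval with one well at its center. The essential spectrum of $h$ is $\{\lambda\in\R:|\tr M(\lambda)|\le2\}$. Off this set, $M(\lambda)$ has a unique eigenvalue $\rho(\lambda)$ with $|\rho(\lambda)|>1$.

\begin{lemma}\label{lem_cavity}
One can choose $\vartheta$ so that $h$ has two isolated simple eigenvalues $0<\lambda_A<\lambda_B$ with the following properties, where $E_0=\lambda_A+\lambda_B$.
\begin{itemize}
\item[(a)] $|\rho(\lambda_A)|>|\rho(\lambda_B)|$.
\item[(b)] If $\lambda,\lambda'\in\Sigma$ and $\lambda+\lambda'=E_0$, then $\{\lambda,\lambda'\}=\{\lambda_A,\lambda_B\}$.
\end{itemize}
\end{lemma}

\begin{proof}
\step{1} We first take for $\vartheta$ the point mass of weight $2\kappa$, where $\kappa\in8\pi\Z-\frac\pi4$ tends to $+\infty$. With $\lambda=q^2$ we have $\tr M=2(\cos q-\kappa\sin q/q)$. In a gap, the solution decaying at $+\infty$ has logarithmic derivative
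\[
\Theta=2\kappa-\frac{q(\cos q-1/\rho)}{\sin q}
\]
just to the left of $s=\frac54$. Since $v$ is even, $\lambda$ is an eigenvalue exactly when
\begin{equation}\label{eq_cavity}
\Theta=-q\tan(5q/4)\qquad\text{or}\qquad\Theta=q\cot(5q/4).
\end{equation}
We examine three ranges of energy.

Let $\lambda=-\sigma^2$ with $\sigma\ge0$. The band condition reads $|\kappa-\sigma\coth\sigma|\le\sigma/\sinh\sigma$. Both this condition and \eqref{eq_cavity} imply $\kappa=\sigma+O((1+\sigma)e^{-\sigma})$. Hence all nonpositive spectrum lies within $o(1)$ of $-\kappa^2$.

Let $0\le q\le0.95\pi$. Here $|\rho|\sim2\kappa\sin q/q$ and $\Theta=2\kappa+O(1)$, the latter also in a complex neighborhood. After clearing denominators and dividing by $2\kappa$, the equations \eqref{eq_cavity} converge to $\cos(5q/4)=0$ and $\sin(5q/4)/q=0$. By Hurwitz's theorem the spectrum in this range consists of two eigenvalues, $\lambda_A\to(2\pi/5)^2$ and $\lambda_B\to(4\pi/5)^2$. Since $\sin q/q$ is decreasing, (a) holds.

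Let $\kappa^2\le\lambda\le\kappa^2+\pi^2$, so that $q=\kappa+o(1)$. Then $\tr M\to2\sqrt2$, $\rho\to1+\sqrt2$ and $\Theta/q\to1+\sqrt2=\tan\frac{3\pi}8$. The right sides of \eqref{eq_cavity}, divided by $q$, tend to $\tan\frac{5\pi}{16}$ and $-\cot\frac{5\pi}{16}$. So this range contains no spectrum.

Now $E_0\to0.8\pi^2<(0.95\pi)^2$. Suppose $\lambda+\lambda'=E_0$ with $\lambda,\lambda'\in\Sigma$. If one of them were nonpositive, the other would lie in the third range, which is impossible. Both therefore lie in the second range, and (b) follows.

\step{2} Fix such a large $\kappa$. Replace the point mass by a smooth even bump of the same mass, supported in $(-\epsilon,\epsilon)$. The quadratic form of $h$ changes by at most $C\epsilon^{1/2}\|\cdot\|_{H^1}^2$. As $\epsilon\to0$, the operators thus converge in the norm resolvent sense with a common lower bound, and the transfer matrices converge too. Condition (b) involves only a bounded part of the spectrum, and $\lambda_A,\lambda_B$ are isolated and simple. By compactness, (a) and (b) persist for small $\epsilon$.
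\end{proof}

From now on $\vartheta$ is fixed. Let $\phi_A,\phi_B$ be the corresponding real normalized eigenfunctions, which decay exponentially.

\subsection{Periodic repetition of the cavity}
Let $v_N$ be the $\ell$-periodic extension of $v|_Q$. It is smooth, because $v$ vanishes near $\pm\ell/2$. For $\xi\in\mathbb A$, let $h_N(\xi)$ be the operator $-d^2/ds^2+v$ on $Q$ with the boundary condition $(\phi,\phi')(\ell/2)=\xi\,(\phi,\phi')(-\ell/2)$.

\begin{lemma}\label{lem_bands}
For large $N$ and all $\xi\in\mathbb A$, the following hold.
\begin{itemize}
\item[(a)] On any fixed compact subset of $\mathbb C\setminus\Sigma$, the resolvent of $h_N(\xi)$ exists and is $O(1)$.
\item[(b)] For $*\in\{A,B\}$, the operator $h_N(\xi)$ has exactly one eigenvalue $\lambda_*(\xi)$ in a fixed small disk around $\lambda_*$. Its Riesz projection $\Pi_*(\xi)$ has rank one. Both are analytic in $\xi$, and $\Pi_*(\xi)=P_{\phi_*}+o(1)$ in norm.
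\item[(c)] There is a real number $t=t_N\ne0$, exponentially small in $N$, such that
\[
\lambda_A(\xi)=\lambda_A+o(t),\qquad\lambda_B(\xi)=\lambda_B+t(\xi+\xi^{-1})+o(t).
\]
\end{itemize}
\end{lemma}

\begin{proof}
Let $M_c$ be the transfer matrix across $(-\frac34,\frac34)$. The monodromy matrix of $v_N$ is conjugate to $M^{2N}M_c$. Off the essential spectrum of $h$, its trace is $\rho^{2N}a+\rho^{-2N}b$, where $a(\lambda),b(\lambda)$ are the diagonal entries of $M_c$ in an eigenbasis of $M$. The eigenvalues of $h_N(\xi)$ there are the solutions of
\begin{equation}\label{eq_disc}
a(\lambda)=\rho(\lambda)^{-2N}(\xi+\xi^{-1})-\rho(\lambda)^{-4N}b(\lambda).
\end{equation}
Up to a nonvanishing factor, $a$ is the Wronskian of the solutions $\phi_\pm$ of $h\phi=\lambda\phi$ that decay at $\pm\infty$. Its zeros are the eigenvalues of $h$. They are simple, because at such a point the derivative of the Wronskian is $\pm\int\phi_-\phi_+\ne0$.

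For $\xi=1$ the operator is self-adjoint, so (a) follows from \eqref{eq_disc}. By Rouch\'e's theorem, \eqref{eq_disc} has one simple root near $\lambda_*$. It is a simple eigenvalue, since a double periodic eigenvalue is a double root. For $\xi=e^{ip}$ with $|p|\le\pi+\log R$, conjugation by $e^{ips/\ell}$ turns $h_N(\xi)$ into $h_N(1)-2ip\ell^{-1}d/ds+p^2\ell^{-2}$. The conjugation and its inverse are $O(1)$, and the perturbation has relative size $O(1/\ell)$. A Neumann series gives (a) and the rank statement in (b).

After a cutoff near $\pm\ell/2$, the function $\phi_*$ is an approximate eigenfunction of $h_N(\xi)$ and of its adjoint. By (a), both $\Pi_*\phi_*$ and $\Pi_*^*\phi_*$ equal $\phi_*+o(1)$. A rank-one operator $\Pi$ satisfies $\langle\phi,\Pi\phi\rangle\,\Pi=\langle\Pi^*\phi,\cdot\,\rangle\,\Pi\phi$, so $\Pi_*=P_{\phi_*}+o(1)$.

Finally, \eqref{eq_disc} shows that $\lambda_*(\xi)-\lambda_*$ is exponentially small. Hence $\rho(\lambda_*(\xi))^{-2N}=\rho(\lambda_*)^{-2N}(1+o(1))$. Substituting this into \eqref{eq_disc} and using Lemma \ref{lem_cavity}(a) gives (c), with $t=\rho(\lambda_B)^{-2N}/a'(\lambda_B)$.
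\end{proof}

\section{The bulk Green function at complex quasi-momentum}
In this section and in Section 5 we use diagonal coordinates $(s,s')$, and we return to $(x_1,x_2)$ in the last step of the proof. The bulk Hamiltonian is
\[
\HH_0=-\partial_s^2-\partial_{s'}^2+v_N(s)+v_N(s').
\]
Its Bloch fibers on $L^2(Q^2)$ are $\HH_0(\xi,\eta)=h_N(\xi)\otimes1+1\otimes h_N(\eta)$. The interface is the line $s=s'$, with period $(\ell,\ell)$. Let $J$ exchange $s$ and $s'$, and put
\[
e_1=\phi_B\otimes\phi_A,\qquad e_2=-Je_1,\qquad P_i=P_{e_i},\qquad E=E_0+\tfrac52t .
\]
Let $f\in\mathcal F(2\log R,|t|/N)$. With $e^{ik}=\xi\eta$, define
\[
\widehat G(\xi,\eta)=t\,\big(E+f(k)-\HH_0(\xi,\eta)\big)^{-1}.
\]

\begin{lemma}\label{lem_symbol}
On $\mathbb A^2$, as an identity of meromorphic functions,
\begin{equation}\label{eq_symbol}
\widehat G=\frac{\Pi_1}{D_1}+\frac{\Pi_2}{D_2}+O(t).
\end{equation}
Here $\Pi_i$, $D_i$ and the remainder are analytic, and
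\[
\Pi_i=P_i+o(1),\qquad D_1=\tfrac52-\xi-\xi^{-1}+o(1),\qquad D_2=\tfrac52-\eta-\eta^{-1}+o(1).
\]
\end{lemma}

\begin{proof}
The spectrum of $\HH_0(1,1)$ consists of sums of two eigenvalues of $h_N(1)\ge\min v$. By Lemmas \ref{lem_cavity}(b) and \ref{lem_bands} and compactness, there is $d>0$ such that, for large $N$, its only spectrum within $3d$ of $E_0$ is the double eigenvalue $\lambda_A(1)+\lambda_B(1)$. The conjugation used in Lemma \ref{lem_bands} shows that the resolvent of $\HH_0(\xi,\eta)$ is $O(1)$ on the circle $|z-E_0|=2d$, and that the Riesz projection of this circle has rank two. This projection therefore equals $\Pi_1+\Pi_2$, where
\[
\Pi_1=\Pi_B(\xi)\otimes\Pi_A(\eta),\qquad\Pi_2=\Pi_A(\xi)\otimes\Pi_B(\eta).
\]
By the maximum principle, the reduced resolvent is $O(1)$ inside the circle. This gives \eqref{eq_symbol} with $tD_1=E+f-\lambda_B(\xi)-\lambda_A(\eta)$ and $tD_2=E+f-\lambda_A(\xi)-\lambda_B(\eta)$. The asymptotics follow from Lemma \ref{lem_bands}.
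\end{proof}

The two fractions in \eqref{eq_symbol} are the two families of wires in the Introduction. We next pass to the fiber along the interface. Let $w^2=e^{ik}$ with $|w|=1$. On the cell $Q^2+\ell(n,n')$, write a function of the fiber as $w^{n+n'}u_{n'-n}$ with $u_j\in L^2(Q^2)$. This identifies the fiber with $\ell^2(\Z;L^2(Q^2))$, and $j=n'-n$ labels the rows. The self-adjoint operator $G(w)=t(E+f(k)-\HH_0(k))^{-1}$ is $O(1)$ by Lemma \ref{lem_symbol}. It acts by convolution with
\begin{equation}\label{eq_kernel}
G_j(w)=\frac1{2\pi i}\oint_{|\zeta|=1}\widehat G(w/\zeta,w\zeta)\,\zeta^{j-1}d\zeta .
\end{equation}
The reflection symmetry, the substitution $\zeta\to-\zeta$, and the reality of $\HH_0$ together with the evenness of $f$ give, respectively,
\begin{equation}\label{eq_sym}
G_{-j}=JG_jJ,\qquad G_j(-w)=(-1)^jG_j(w),\qquad\overline{G_j(\bar w)}=G_j(w).
\end{equation}
The bar over an operator denotes complex conjugation.

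\begin{proposition}\label{prop_modes}
For large $N$, the kernels $G_j$ extend analytically to $\mathbb B=\{\frac12\le|w|\le8\beta\}$. For $j\ge0$,
\begin{equation}\label{eq_modes}
G_j=(m/2)^jA+\nu^jB+C_j,
\end{equation}
where all functions are analytic on $\mathbb B$ and
\begin{gather*}
m=w+o(1),\qquad\nu=\frac1{2w}+o(1),\\
A=\tfrac23P_1+o(1),\qquad B=\tfrac23P_2+o(1),\qquad\sup_{j\ge0}\|C_j\|=o(1).
\end{gather*}
Moreover $m(-w)=-m(w)$ and $m(\bar w)=\overline{m(w)}$.
\end{proposition}

\begin{proof}
Put $\xi=w/\zeta$ and $\eta=w\zeta$. Our choice of $R$ keeps $(\xi,\eta)$ in $\mathbb A^2$ throughout the proof. The limit of $D_1$ has simple zeros at $\zeta=w/2$ and $2w$. The limit of $D_2$ has simple zeros at $\zeta=1/(2w)$ and $2/w$. By Rouch\'e's theorem, for $w\in\mathbb B$ the function $D_1$ has a unique zero $m(w)/2$ in $|\zeta-w/2|\le|w|/4$. Likewise $D_2$ has a unique zero $\nu(w)$ in $|\zeta-1/(2w)|\le1/(4|w|)$. These zeros are analytic in $w$ and have the stated asymptotics. The symmetries of $m$ follow from uniqueness.

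For $|w|=1$, shrink the contour in \eqref{eq_kernel} to $|\zeta|=1/(64\beta)$, treating the three terms of \eqref{eq_symbol} separately. The first term has only the pole $m/2$ between the contours, and the second has only the pole $\nu$. We obtain \eqref{eq_modes}, where $A$ and $B$ are the values of $\Pi_i/(\zeta\partial_\zeta D_i)$ at these poles and $C_j$ is the integral over the small circle. At both poles $\zeta\partial_\zeta D_i\to\frac32$.

These expressions are analytic on all of $\mathbb B$, because $D_1$ and $D_2$ stay away from zero on the small circle. There $\widehat G$ converges uniformly to $P_1/(\frac52-\xi-\xi^{-1})+P_2/(\frac52-\eta-\eta^{-1})$. This limit is analytic in $\zeta$ inside the circle and vanishes at $\zeta=0$, so it contributes nothing for $j\ge0$. Hence $\sup_j\|C_j\|=o(1)$.
\end{proof}

We now introduce a norm in which \eqref{eq_modes} is a small perturbation, uniformly in $j$. Since $m=w+o(1)$ on $\mathbb B$, it is a conformal coordinate on a neighborhood of $\{1\le|w|\le6\beta\}$. Within this annulus define
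\[
\Omega=\{|m|\le2\beta\},\qquad\Gamma=\{|m|=2\beta\},\qquad\Omega'=\{|m|\le4\beta\}.
\]
Thus $\Omega$ is the closed ring between the unit circle and the analytic curve $\Gamma$.

Let $\mathfrak A$ consist of the functions $g$ that are continuous on $\Omega$, analytic in its interior, and given on $\Gamma$ by an absolutely convergent series $\sum_{n\in\Z}g_nm^n$. With the norm
\[
\|g\|_{\mathfrak A}=\max\Big\{\sup_\Omega|g|,\ \sum_{n\in\Z}|g_n|(2\beta)^n\Big\},
\]
it is a Banach algebra. We use the same norm for vector-valued and operator-valued functions. Cauchy's estimates on $\beta\le|m|\le4\beta$ show that $\|g\|_{\mathfrak A}\le3\sup_{\mathbb B}|g|$ when $g$ is analytic on $\mathbb B$.

\begin{corollary}\label{cor_green}
Put $G_j^0=\frac23\,2^{-|j|}(m^jP_1+m^{-j}P_2)$. Then, uniformly in $j\in\Z$,
\begin{equation}\label{eq_green}
\|G_j^0\|_{\mathfrak A}\le2\beta^{|j|},\qquad\|G_j-G_j^0\|_{\mathfrak A}\le o(1)\,\beta^{|j|}.
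\end{equation}
\end{corollary}

\begin{proof}
We have $\|m/2\|_{\mathfrak A}=\beta$. The functions $\nu$ and $1/(2m)$ have norm at most $\frac34$ and differ by $o(1)$. Hence $\|\nu^j-(2m)^{-j}\|_{\mathfrak A}\le j(\frac34)^{j-1}o(1)$. The case $j\ge0$ now follows from \eqref{eq_modes}, and the case $j<0$ from \eqref{eq_sym}.
\end{proof}

\section{Rapidly decaying defects: proof of Proposition \ref{prop_fast}}
This section uses the coordinates of Definition \ref{def_model} and is independent of the others.

\begin{proof}[Proof of Proposition \ref{prop_fast}]
\step{1} Let $T(k,p)=(-i\partial_1+p)^2+(-i\partial_2+k)^2+V_0-E$ on $\R^2/\Z^2$, and let $\mathcal S=\{|\re k-\frac\pi2|<\frac\pi4\}$. Without the term $V_0-E$, this operator is diagonal in the Fourier basis. Its eigenvalues are $z_+z_-$, where $z_\pm=2\pi n_2+k\pm i(2\pi n_1+p)$. If $k\in\mathcal S$ and $\im p\in\pi\Z$, then $|\re z_\pm|\ge\frac\pi4$. Also $\re(z_--z_+)=2\im p$ and $\im(z_++z_-)=2\im k$. Therefore
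\begin{equation}\label{eq_thomas}
|z_+z_-|\ge\tfrac\pi4\max\{|\im p|,|\im k|\}.
\end{equation}
Choose $Y\in\pi\mathbb N$ with $\frac4\pi\|V_0-E\|_\infty<Y<\gamma/2$. By \eqref{eq_thomas}, $T(k,p)$ is invertible for $k\in\mathcal S$ and $\im p=\pm Y$.

Let $Z$ be the set of $(k,p)$ at which $T$ is not invertible, with $k\in\mathcal S$, $|\im p|<Y$ and $p$ taken modulo $2\pi$. It is locally the zero set of an analytic function, and its projection to $\mathcal S$ is proper. Outside a discrete subset of $\mathcal S$, it is therefore a finite unbranched covering.

For $k=\frac\pi2+i\tau$ with $\tau$ large, \eqref{eq_thomas} gives $\|T^{-1}\|=O(1/\tau)$ on the lines $\im p\in\pi\Z$. This remains true when $V_0-E$ is multiplied by any number in $[0,1]$. The free operator has one simple characteristic value modulo $2\pi$ between any two consecutive lines. By the operator Rouch\'e theorem \cite{GS}, so does $T(k,\cdot)$.

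\step{2} Put $g=e^{-\gamma|x_1|/2}$ and write $W=gW'g$ with $W'$ bounded. Realize $\HH_0(k)$ as $-\partial_1^2+(-i\partial_2+k)^2+V_0$ on $\R\times(\R/\Z)$. The operator $K(k)=g(\HH_0(k)-E)^{-1}g$ is compact and analytic near the real axis. Suppose $E$ is an eigenvalue of $\HH_e$. Then $1+W'K(k)$ fails to be invertible on a set of real $k$ of positive measure. By the analytic Fredholm theorem, it fails to be invertible along every analytic continuation of $K$.

The Floquet transform in $x_1$ gives $K=K_0$ for real $k$, where
\[
K_y(k)=\int_0^{2\pi}\Phi(k,p+iy)\,dp,\qquad\Phi(k,p)=\frac1{2\pi}\,ge^{ipx_1}\,T(k,p)^{-1}\operatorname{Per}\,e^{-ipx_1}g ,
\]
and $\operatorname{Per}$ sums over integer translations in $x_1$. For $|\im p|<\gamma/2$, the function $\Phi$ is compact-valued, meromorphic and $2\pi$-periodic in $p$. Hence, for real $k\in\mathcal S$, $K$ equals $K_Y$ plus $2\pi i$ times the sum of the residues of $\Phi$ in $0<\im p<Y$.

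Continue this expression within $\mathcal S$, avoiding the discrete set, to a point $\frac\pi2+i\tau$ with $\tau$ large. The result is $K_Y$ plus the contributions of at most $2Y/\pi$ points of $Z$. By Step 1, each contribution equals $K_y-K_{y+\pi}$ for some $y\in\pi\Z$ with $-Y\le y<Y$. The continuation of $K$ thus has norm $O(1/\tau)$. So $1+W'K$ is invertible there, which is a contradiction.
\end{proof}

\section{Prescribed interface bands: proof of Theorem \ref{thm_main}}
We need a bump that couples the two families of wires. Choose an interval on which $\phi_A$ and $\phi_B$ do not vanish. Their ratio is not constant there, since $\lambda_A\ne\lambda_B$. Hence $e_1/e_2$ takes infinitely many values, and the functions $e_1^2$, $e_2^2$, $e_1e_2$ are linearly independent. So there is a real $\chi\in C_c^\infty(\R^2)$ with
\begin{equation}\label{eq_chi}
\langle e_1,\chi e_1\rangle=\langle e_2,\chi e_2\rangle=0,\qquad\langle e_1,\chi e_2\rangle=1 .
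\end{equation}
By averaging, we may assume $\chi(s,s')=\chi(s',s)$. For large $N$ its support lies in $Q^2$. We look for the defect in the form $W=tU$, where
\begin{equation}\label{eq_defect}
U(s,s')=\sum_{n,n'\in\Z}c_{|n'-n|}\,\chi(s-n\ell,s'-n'\ell),\qquad c_j=\tfrac32\delta_{j0}+y_j .
\end{equation}
The term $\frac32\delta_{j0}$ creates the interface band, and the sequence $y=(y_j)_{j\ge0}$ shapes it. We take $y$ in the Banach space with norm $\|y\|=\sum_j\beta^{2j}|y_j|$, and allow complex $y$ for the moment. In the fiber, $U$ multiplies $u_j$ by $c_{|j|}\chi$. For real $y$, the number $E+f(k)$ is an eigenvalue of $\HH_e(k)$ exactly when $u=G(w)Uu$ has a nonzero square summable solution.

\begin{proof}[Proof of Theorem \ref{thm_main}]
\step{1} We reduce the eigenvalue problem to a scalar equation. Put
\[
e_\pm=\frac{e_1\pm e_2}{\sqrt2},\qquad\widetilde U_j=c_{|j|}\chi-\tfrac32\delta_{j0}P_{e_+},
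\]
and consider
\begin{equation}\label{eq_u}
u_j=\sum_{i\in\Z}G_{j-i}\widetilde U_iu_i+G_je_+,\qquad F=\tfrac32\langle e_+,u_0\rangle-1 .
\end{equation}
We solve this in the space $\mathcal X$ of sequences of $L^2(\R^2)$-valued functions of $w$ with norm $\sup_j\beta^{-|j|}\|u_j\|_{\mathfrak A}$. Since $|j-i|+|i|-|j|\le2|i|$, the bounds \eqref{eq_green} show that $G\widetilde U$ and $G^0\widetilde U$ are bounded on $\mathcal X$. They are affine in $y$ with uniformly bounded linear parts, and they differ by $o(1)$ for $\|y\|\le1$.

At $y=0$, the operator $\widetilde U$ acts only in the row $j=0$. Inverting $1-G^0\widetilde U$ then amounts to inverting
\begin{equation}\label{eq_block}
1-G_0^0\widetilde U_0=1-(P_1+P_2)(\chi-P_{e_+}).
\end{equation}
By \eqref{eq_chi}, the compression of $\chi$ to the range of $P_1+P_2$ is $P_{e_+}-P_{e_-}$. So \eqref{eq_block} is block triangular with diagonal blocks $1+P_{e_-}$ and $1$, and it is invertible.

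By a Neumann series there is $\epsilon_0>0$, independent of large $N$ and of $f$, such that \eqref{eq_u} has a unique solution in $\mathcal X$ for $\|y\|<\epsilon_0$. The same holds with $G^0$ in place of $G$, and we call the resulting scalar function $F^0$. Both $F$ and $F^0$ are bounded analytic maps from this ball to $\mathfrak A$, and
\begin{equation}\label{eq_close}
\sup_{\|y\|<\epsilon_0}\|F(y)-F^0(y)\|_{\mathfrak A}=o(1).
\end{equation}
As a series in $m$, the function $F^0(y)$ does not depend on $N$ or $f$.

\step{2} We linearize $F^0$. At $y=0$ the solution is $u_j=G_j^0e_+$, because $(P_1+P_2)(\chi-P_{e_+})e_+=0$. Hence $F^0(0)=0$. The derivative $\dot u$ in the direction $y$ satisfies
\[
\dot u_0=(P_1+P_2)(\chi-P_{e_+})\dot u_0+\sum_{j\in\Z}y_{|j|}\,G^0_{-j}\chi G_j^0e_+ .
\]
In particular $\dot u_0$ lies in the range of $P_1+P_2$, so the first term on the right is orthogonal to $e_+$. By \eqref{eq_chi},
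\[
\langle e_+,G^0_{-j}\chi G_j^0e_+\rangle=\tfrac29\,4^{-|j|}(m^{2j}+m^{-2j}).
\]
We arrive at the precise form of \eqref{eq_idea}:
\begin{equation}\label{eq_linear}
dF^0(0)\,y=\frac23\Big[y_0+\sum_{j\ge1}4^{-j}y_j\,(m^{2j}+m^{-2j})\Big].
\end{equation}

\step{3} We remove the nonnegative powers of $m$. For $g\in\mathfrak A$ define $(Lg)_j=\frac32\,4^jg_{2j}$, $j\ge0$. Then $\|Lg\|\le\frac32\|g\|_{\mathfrak A}$, and $L\,dF^0(0)$ is the identity by \eqref{eq_linear}. Choose $\epsilon_1<\epsilon_0/2$ so that the derivative of $y-LF^0(y)$ has norm at most $\frac14$ for $\|y\|\le\epsilon_1$. By \eqref{eq_close} and Cauchy's estimate, for large $N$ the map
\[
\Psi(y)=y-LF(y)
\]
has Lipschitz constant at most $\frac12$ on this ball, and $\Psi(0)=o(1)$.

The symmetries \eqref{eq_sym}, those of $m$, and uniqueness in \eqref{eq_u} have three consequences. First, $u_j(-w)=(-1)^ju_j(w)$, so $F$ contains only even powers of $m$. Second, for real $y$ we have $F(\bar w)=\overline{F(w)}$, so the coefficients $F_n$ are real. Third, since $Je_+=-e_+$,
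\begin{equation}\label{eq_odd}
u_{-j}=-Ju_j .
\end{equation}
Thus $\Psi$ preserves real sequences, and it has a real fixed point with $\|y\|=o(1)$. We fix this $y$. Then
\begin{equation}\label{eq_negative}
F=\sum_{n<0}F_nm^n\qquad\text{on }\Gamma .
\end{equation}

\step{4} We prove that $F\equiv0$. Let $|w|=1$, and let $\mathbf e$ be the sequence with $e_+$ in the row $j=0$ and zero elsewhere. The sequence $\varphi=\widetilde Uu+\mathbf e$ is summable, since $\|u_j\|\le C\beta^{|j|}$ and $\|y\|<\infty$. Hence $u=G(w)\varphi$ is square summable. As $G(w)$ and $\widetilde U$ are self-adjoint,
\[
\langle e_+,u_0\rangle=\langle\varphi,G(w)\varphi\rangle-\langle\widetilde Uu,u\rangle\in\R .
\]
So $\im F=0$ on the unit circle.

The series in \eqref{eq_negative} defines a function $F_{\rm out}$ of $m$ that is continuous for $|m|\ge2\beta$, analytic for $|m|>2\beta$, and zero at infinity. By Morera's theorem it continues $F$ analytically across $\Gamma$ to the interior of $\Omega'$. The maximum principle for $\im F$ on $\Omega'$ gives
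\[
\max_{|m|=2\beta}|\im F_{\rm out}|\le\max_{|m|=4\beta}|\im F_{\rm out}| .
\]
Thus $|\im F_{\rm out}|$ attains its maximum over $\{|m|\ge2\beta\}\cup\{\infty\}$ at an interior point. Hence $F_{\rm out}$ is constant, and so it vanishes. By the identity theorem, $F=0$ on $\Omega$.

\step{5} We identify the spectrum of the fibers. Let $|w|=1$. The identity $F=0$ says that $\frac32P_{e_+}u_0=e_+$. So $u\ne0$ and $\varphi=Uu$, and therefore $u=G(w)Uu$. Hence $E+f(k)$ is an eigenvalue of $\HH_e(k)$ for every real $k$. By \eqref{eq_odd}, the eigenfunction is odd under $s\leftrightarrow s'$.

The self-adjoint operator $\widetilde\HH(k)=\HH_0(k)+t\widetilde U$, with $\widetilde U$ compressed to the fiber, differs from $\HH_e(k)$ by an operator of rank one. Recall that $G(w)=O(1)$, $G_0=G_0^0+o(1)$ and $\|y\|=o(1)$. The reduction to \eqref{eq_block} therefore also inverts $1-G(w)\widetilde U$ on square summable sequences, with a uniform bound. So there is a constant $C_1$, independent of large $N$, $k$ and $f$, which bounds the norms of $G(w)$ and of
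\[
t\big(E+f(k)-\widetilde\HH(k)\big)^{-1}=\big(1-G(w)\widetilde U\big)^{-1}G(w).
\]
Let $\mathcal I$ be the open interval with center $E$ and radius $|t|/(2C_1)$. Since $|f|\le|t|/N$, for large $N$ it contains $E+f(k)$ and meets neither $\Spec(\HH_0(k))$ nor $\Spec(\widetilde\HH(k))$. A rank-one perturbation creates at most one eigenvalue in a gap, counted with multiplicity. This proves \eqref{eq_main} and simplicity.

\step{6} We return to the original coordinates by setting $s=\ell(x_2-x_1)$ and $s'=\ell(x_2+x_1)$. Then $\Delta_x=2\ell^2(\partial_s^2+\partial_{s'}^2)$, so all potentials and energies are multiplied by $2\ell^2$. The bulk potential becomes $\Z^2$-periodic, the shift $(\ell,\ell)$ becomes $x_2\mapsto x_2+1$, and $s\leftrightarrow s'$ becomes $x_1\mapsto-x_1$.

In the row $j$ we have $|x_1|\le(|j|+1)/2$ and $|c_{|j|}|\le2\beta^{-2|j|}$. Hence
\[
|W(x)|\le4\ell^2|t|\,\|\chi\|_\infty\,\beta^{2}\beta^{-4|x_1|}\le e^{-\gamma|x_1|}
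\]
for large $N$, because $t$ is exponentially small. Since $v\le0$ and $E_0>0$, the rescaled energy exceeds $2+\max V_0$ for large $N$. All estimates were uniform in $f$, so one value of $N$ works for every $f$. The theorem follows with $r=2\log R$ and $\delta=2\ell^2|t|/N$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_flat}]
By \eqref{eq_main}, $P$ is a direct integral of rank-one projections and $\HH_eP=EP$. So $E$ is isolated and has infinite multiplicity, and ii) follows. Since $P$ is a contour integral of the resolvent, the Combes-Thomas estimate \cite{CT} shows that it maps compactly supported functions to exponentially decaying ones. This proves i).

The Dirichlet operator on the half-plane is the restriction of $\HH_e$ to functions odd in $x_1$. The range of $P$ consists of such functions, which proves iii).

For iv), we have $\varepsilon_0\ge2$ and $|W|\le1$. The operator $-\varepsilon^{-1}\Delta-1$ on $L^2(\varepsilon\,dx)$ is unitarily equivalent to $\varepsilon^{-1/2}(\HH_e-E)\varepsilon^{-1/2}$. The latter is self-adjoint, with closed range and infinite-dimensional kernel. So $0$ is an isolated eigenvalue of infinite multiplicity. In the same way $-\varepsilon_0^{-1}\Delta-1$ is invertible, because $\HH_0-E$ is.
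\end{proof}

\end{document}
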